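\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Filtered Floer Homology of the Plane\\ is Torsion Free}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\rot}{{\rm rot}}
\newcommand{\HF}{{\rm HF}}
\newcommand{\step}[2]{\medskip\noindent{\bf Step~#1.} {\it #2}\medskip\par\noindent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\maketitle

\begin{abstract}
The filtered Floer homology of an area preserving map of the plane is
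shown to be torsion free over the integers, in every degree and every
action window. In particular its barcode is independent of the coefficient
field. Moreover, the spectral invariant is the only continuous way of
selecting the action of an orbit of index one. Both results come from a
discrete curvature flow on braids, which trades index for area.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

In all that follows the plane $\C$ carries its standard area form and
$\rho$ is a real number which is not an integer. Let $\cH_\rho$ be the set
of smooth functions $H:\R/\Z\times\C\to\R$ such that
$H_t(z)+\rho\pi|z|^2$ depends only on $t$ outside a compact set.
Signs are chosen so that $-\rho\pi|z|^2$ generates the counterclockwise
rotation with $\rho$ turns per unit time. Denote the flow of $H$ by
$\phi^t$. A fixed point $x$ of $\phi^1$ has an action
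$$
\cA(x):=\int_0^1H_t(\phi^t(x))\,dt+
\bigl(\mbox{signed area enclosed by the orbit}\bigr)
$$
and a rotation number $\rot(x)$, the average number of turns of the
linearized flow. If $x$ is nondegenerate, its Conley--Zehnder index
$\mu(x)$ is $2\,\rot(x)$ when $\rot(x)\in\Z$ and is
$2\lfloor\rot(x)\rfloor+1$ otherwise. The fixed points with action in a
window $(a,b]$ generate a Floer complex, with homology
$\HF^{(a,b]}_*(H;\Z)$.

Our first main result is that these groups are always torsion free
(Theorem~\ref{thm:torsion}). This is special to dimension two: on $\C^2$
it fails for a $C^2$-small Hamiltonian with a sublevel set that retracts
onto a projective plane. The second is that, for $0<\rho<1$, there is
exactly one continuous function on $\cH_\rho$ whose value at each
nondegenerate Hamiltonian is the action of a fixed point of index one
(Theorem~\ref{thm:unique}). The proof computes this function, which is the
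spectral invariant, from Nielsen--Thurston theory alone
(Theorem~\ref{thm:flow}).

The starting point is the formula of Robbin and Salamon~\cite{RS} for the
Viterbo--Maslov index of a strip bounded by two curves. It reads the index
off from the degree function of the strip, whose integral is the area, and
it underlies the combinatorial Floer homology of~\cite{DRS}. For a
Hamiltonian the degree function is replaced by the linking function
$\ell(x,\cdot)$, whose integral is the action. The corresponding index
formula is the Gauss--Bonnet identity
\begin{equation}\label{eq:index}
\mu(x)=\sum_i(2-p_i)\,\ell(x,\Delta_i)-j_0
\end{equation}
for a pseudo-Anosov map with $p_i$ prongs at the hole $\Delta_i$
(Lemma~\ref{le:index}). It says that adding the area $p_i-2$ to each hole
lowers every action by the index, up to a constant. Repeating this step
closes any window between two consecutive degrees.

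The closest earlier results are the following. Humili\`ere, Le~Roux and
Seyfaddini~\cite{HLS} proved a uniqueness theorem and a dynamical formula
for spectral invariants of \emph{autonomous} Hamiltonians on surfaces.
Theorem~\ref{thm:unique} covers time dependent Hamiltonians, with the index
condition in place of their max formula. Connery-Grigg~\cite{CG} introduced
a variant of the spectral invariant on closed surfaces and described it in
terms of braids; its planar version is identified with the usual invariant
in Corollary~\ref{cor:pss}. Kawamoto and Shelukhin~\cite{KS} showed that
spectral invariants can depend on the coefficients in higher dimensions.
Gautschi~\cite{GAU} and Cotton-Clay~\cite{CC} computed the
\emph{unfiltered} Floer homology of mapping classes from the
Nielsen--Thurston normal form. For curves, related rigidity goes back to the
uniqueness of decompositions of fronts due to Chekanov and
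Pushkar~\cite{CP}. We do not treat closed surfaces, and we do not prove that
the formula of~\cite{HLS} persists in the time dependent case.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Windows and Selectors}\label{sec:WS}

We use three standard facts about Floer homology (see~\cite{FH,SZ}).

\smallskip\noindent{\bf (F1)}
For nondegenerate $H\in\cH_\rho$ the Floer complex is the free abelian
group on the fixed points. Its boundary operator $\p$ lowers the index by
one and lowers the action. Put $\HF^{(a,b]}:=0$ for $b\le a$.
If $\sup|H-H'|<\eta$, there are continuation maps
$\HF^{(a,b]}_*(H)\to\HF^{(a+\eta,b+\eta]}_*(H')$, and likewise from $H'$
to~$H$, whose composites are the natural maps between windows.

\smallskip\noindent{\bf (F2)}
Composing the flow with one full rotation replaces $\rho$ by $\rho+1$,
raises all indices by two, and otherwise preserves the filtered complex.
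Reversing time changes the signs of $\rho$, $\cA$, $\mu$ and transposes $\p$.

\smallskip\noindent{\bf (F3)}
Where $H$ is autonomous and $C^2$-small, the fixed points are the critical
points, $\mu$ is the Morse index minus one, and the local Floer homology
is the Morse homology.

\smallskip
Denote by $T_H(a,b)$ the torsion subgroup of $\HF_0^{(a,b]}(H;\Z)$.

\begin{definition}[{\bf Clear Windows}]\label{def:clear}\rm
A pair $(a,b)$ is {\bf $\delta$-clear} for a nondegenerate Hamiltonian if,
for some regular almost complex structure, the following holds.
No generator of index one has action within $\delta$ of $b$, and no
generator of index zero with action within $\delta$ of $a$ occurs in the
boundary of a generator. The pair is $\delta$-clear for an arbitrary $H$
if it is so for nondegenerate Hamiltonians arbitrarily close to $H$.
\end{definition}

\begin{lemma}[{\bf Stability}]\label{le:stable}
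If $(a,b)$ is $\delta$-clear for two nondegenerate Hamiltonians with
$\sup|H-H'|<\delta/2$, then $T_H(a,b)\cong T_{H'}(a,b)$.
Thus $T_H(a,b)$ is defined for every $H$ for which $(a,b)$ is clear, and it
is constant along every continuous family of triples $(H,a,b)$ which are
$\delta$-clear for a fixed $\delta$.
\end{lemma}

\begin{proof}
The group $T_H(a,b)$ is the torsion subgroup of the cokernel of the matrix
of $\p$ from index one to index zero within the window. Moving $a$ and $b$
by at most $\delta$ only adds or deletes zero rows and zero columns, so the
natural maps are isomorphisms on torsion. For $\eta:=\delta/2$ continuation
gives
$$
T_H(a-\eta,b-\eta)\to T_{H'}(a,b)\to T_H(a+\eta,b+\eta)
\to T_{H'}(a+2\eta,b+2\eta).
$$
Any two consecutive arrows compose to an isomorphism. Hence the middle
arrow is an isomorphism.
\end{proof}

\begin{definition}[{\bf Selectors}]\label{def:selector}\rm
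Let $0<\rho<1$. A {\bf selector} is a function $c:\cH_\rho\to\R$ with the
following properties.

\smallskip\noindent{\bf (i)}
$c(H_\nu)\to c(H)$ whenever $H_\nu\to H$ in the $C^\infty$ topology and the
differences $H_\nu-H$ depend only on $t$ outside a fixed compact set.

\smallskip\noindent{\bf (ii)}
If $H$ is nondegenerate, $c(H)$ is the action of a fixed point of index one.
\end{definition}

For $0<\rho<1$ the total Floer homology has rank one and lies in degree
one. The least action level at which its generator is represented, over any
field, is a selector. This is the {\bf spectral invariant}.

\begin{remark}\label{rmk:relevant}\rm
{\bf (i)} Call a fixed point {\bf relevant} if $0\le\rot(x)\le1$. After a
small perturbation all generators of index zero or one lie near relevant
fixed points. So every selector takes as its value the action of a relevant
fixed point. Likewise $(a,b)$ is $\delta$-clear if no relevant fixed point
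has action within $2\delta$ of $a$ or $b$.

\smallskip\noindent{\bf (ii)}
The filtered complex is unchanged if $\phi^1$ is conjugated, or if $H$ is
replaced by another element of $\cH_\rho$ with the same time-one map and
the same actions. The same holds for every selector. Indeed, the group of
compactly supported area preserving diffeomorphisms of $\C$ is
contractible, so these changes can be made along a path with constant
actions.
\end{remark}

\begin{theorem}\label{thm:torsion}
Let $H\in\cH_\rho$ and suppose that $a<b$ are not action values. Then
$\HF^{(a,b]}_k(H;\Z)$ is torsion free for every $k$. The Floer barcode of
$H$ is the same over all fields.
\end{theorem}

\begin{theorem}\label{thm:unique}
For $0<\rho<1$ the spectral invariant is the only selector.
\end{theorem}

Compactly supported Hamiltonians are included in the usual way, by giving
them a small slope at infinity. We first prove both theorems for maps whose
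area is concentrated in finitely many periodic discs
(Sections~\ref{sec:W}--\ref{sec:FLOW}). The general case is reduced to this
one in Section~\ref{sec:SMOOTH}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weighted Maps}\label{sec:W}

Let $D\subset\C$ be a closed round disc. Consider diffeomorphisms $f$ of
$D$ that come with an isotopy $f_t$ from the identity which, near $\p D$,
is the rotation through $\rho t$ turns. For $x\ne y$ let $\ell(x,y)$ be the
number of turns made by $f_t(y)-f_t(x)$ for $0\le t\le1$. This function is
bounded. It assigns a real rotation number to every invariant circle.

Let $\om$ be an $f$-invariant area form which is rotation invariant
near~$\p D$, and let $h\in\R$. Identify $(D,\om)$ with a standard disc by
Moser's theorem and extend $f$ by the rotation. The result is generated by
an element of $\cH_\rho$ with mean value $h$ on $\p D$, and its actions are
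\begin{equation}\label{eq:action}
\cA(x)=h+\int_D\ell(x,\cdot)\,\om .
\end{equation}
This well known formula (cf.~\cite{GG}) follows by differentiating the
angle of $f_t(y)-f_t(x)$ and applying Stokes' theorem in $y$.

\begin{definition}[{\bf Weighted Maps}]\label{def:weighted}\rm
A {\bf weighted map} $W=(f,\nu,h)$ consists of the following data.

\smallskip\noindent{\bf (i)}
A diffeomorphism $f$ as above which preserves some area form, and finitely
many disjoint closed discs (the {\bf cells}) and closed annuli (the
{\bf walls}) in the interior of $D$. The cells are permuted by $f$, and the
first return map is the identity near each of them. Each wall is invariant
and has polar coordinates in which $f$ is a rotation near it. The rotation
number of a wall is less than zero (a {\bf low} wall) or greater than one
(a {\bf high} wall).

\smallskip\noindent{\bf (ii)}
A smooth invariant $2$-form $\nu\ge0$ supported in the cells. Its integral
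over a cell is the {\bf weight} of the cell, and its total integral is the
{\bf mass}.

\smallskip\noindent{\bf (iii)}
A smooth function $h$ which is locally constant off the walls and is a
monotone function of the radius on each wall. Its {\bf jump}, the outer
value minus the inner value, is nonnegative on low walls and nonpositive on
high walls.

\smallskip\noindent
$W$ is {\bf integral} if the weights and the values of $h$ off the walls
are integers.
\end{definition}

Choose an invariant area form $\om_0$ which is rotation invariant on the
walls and near $\p D$. A {\bf realization} of $W$ is the map obtained by
following $f$ with the time-one flow of $h$ for the area form
$\nu+\eps\om_0$, where $\eps>0$. This flow makes the rotation numbers
smaller on low walls and larger on high walls, so there are no relevant
fixed points in the walls. The remaining fixed points are those of $f$.
By~\eqref{eq:action} their actions differ by $O(\eps)$ from
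\begin{equation}\label{eq:Waction}
\cA_W(x):=h(x)+\int_D\ell(x,\cdot)\,\nu .
\end{equation}

If $W$ is integral then $\cA_W(x)\in\Z$, because the sum of $\ell(x,\cdot)$
over a periodic orbit is a winding number. So, for $a,b\in\Z+\frac12$ and
small $\eps$, the pair $(a,b)$ is clear for the realization. We denote the
resulting group by $T_W(a,b)$. Likewise a selector $c$ takes a value
$O(\eps)$-close to an integer, which we denote by $c(W)$. Neither depends
on $\eps$ or $\om_0$, as these range over convex sets.

\begin{lemma}[{\bf Moves}]\label{le:moves}
The following moves between integral weighted maps preserve the mass,
the groups $T_W(a,b)$, and the numbers $c(W)$.

\smallskip\noindent{\bf (a)}
An isotopy of $f$ relative to a neighborhood of the cells, the walls,
and~$\p D$.

\smallskip\noindent{\bf (b)}
Declaring or forgetting cells of weight zero or walls with jump zero.

\smallskip\noindent{\bf (c)}
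Replacing $(\nu,h)$ by a pair with the same mass which gives the same
action to every relevant fixed point.
\end{lemma}

\begin{proof}
In~(a), Moser's argument allows us to choose the isotopy so that it
preserves a smooth family of forms $\om_0$. In~(b) the realization need not
change. In~(c) we interpolate linearly. In each case we get a compact path
of realizations along which all relevant actions stay $O(\eps)$-close to
integers. Now apply Lemma~\ref{le:stable} and Remark~\ref{rmk:relevant}.
\end{proof}

\begin{theorem}[{\bf Curvature Flow}]\label{thm:flow}
From every integral weighted map $W$ of positive mass one can construct
an integral weighted map $W'$ of smaller mass such that
\begin{equation}\label{eq:flow}
T_W(a,b)\cong T_{W'}(a,b-1),\qquad c(W)=c(W')+1
\end{equation}
for all $a,b\in\Z+\frac12$ and, when $0<\rho<1$, for every selector $c$.
\end{theorem}

The construction of $W'$ uses only the weights, the jumps, and the
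Nielsen--Thurston normal form of $f$. It involves neither the selector nor
Floer theory.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Normal Form}\label{sec:NF}

\begin{lemma}[{\bf Reduction}]\label{le:reduce}
After a sequence of moves an integral weighted map has the following
properties.

\smallskip\noindent{\bf (i)}
All weights and jumps are nonzero, and every wall encloses a cell.

\smallskip\noindent{\bf (ii)}
Suppose $m\ge2$ disjoint discs, with boundaries in the complement of the
cells and walls, are cyclically permuted by $f$ up to isotopy in this
complement. Then each of them contains at most one cell.
\end{lemma}

\begin{proof}
Among all weighted maps obtained by moves choose one with the least total
number of cells and walls. By~(b) no weight or jump is zero. If some wall
encloses no cell, take an innermost such wall. By~(a) we may assume that
$f$ is a rotation inside it, with the rotation number of the wall. Then
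there is no relevant fixed point inside. So the jump can be removed by~(c)
and the wall by~(b), contradicting minimality.

In~(ii) the discs contain no walls, since walls are invariant. By~(a) we may
assume that $f$ permutes the discs and that the return map is the identity
near their boundaries. Declare a new orbit of $m$ cells there, one in each
disc. No fixed point lies in the discs, so~\eqref{eq:Waction} depends only
on the total weight in each disc. Move this weight to the new cells by~(c)
and forget the old ones. If a disc contained two cells, this would again
contradict minimality.
\end{proof}

Now assume that $W$ has positive mass and is reduced as in
Lemma~\ref{le:reduce}. Apply the Nielsen--Thurston classification~\cite{FM}
to the complement of the cells and walls. By~(ii) every reducing curve is
invariant. So, after an isotopy, $D$ contains finitely many disjoint
invariant {\bf pieces}, each a disc with at least two holes, on which $f$ is
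periodic or pseudo-Anosov. A hole of a piece is either invariant or is a
neighborhood of one cell of period at least two. By~(i) every hole contains
a cell of positive weight. We refine this picture as follows.

\medskip\noindent{\bf Periodic pieces.}
On such a piece $f$ is conjugate to a rotation of the disc, with rotation
number $j/m$ in lowest terms. If $m\ge2$ and the center belongs to the
piece, open it up to a new invariant hole.

\medskip\noindent{\bf Pseudo-Anosov pieces.}
Regard the boundary circles as punctures, and puncture the piece also at
its singular points. The latter have $p\ge3$ prongs and the former have
$p\ge1$ prongs. Near a puncture there are area coordinates
$(\sigma,\theta)\in(0,\sigma_0)\times\R/\Z$ in which the map is a rotation
through a multiple of $1/p$, composed with the time-one flow of a constant
multiple of $\sigma\sin2\pi p\theta$. As in~\cite{GK,CC}, we replace this
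Hamiltonian by the same multiple of
\begin{equation}\label{eq:collar}
g(\sigma)\sin2\pi p\theta .
\end{equation}
Here $g=0$ for $\sigma\le0$, $g'>0$ for $\sigma>0$, $g''>0$ for small
$\sigma>0$, and $g(\sigma)=\sigma$ beyond a small constant. The new map is
area preserving and extends to $\sigma\le0$ as a rotation. So every
puncture becomes a boundary circle, and an invariant one has rotation
number $j/p$ for some $j\in\Z$. There are no fixed points in the collar
$\sigma>0$. Indeed, the flow of~\eqref{eq:collar} preserves the rays
$\sin2\pi p\theta=0$ and the sectors between them, and it moves every point
monotonically, while a nontrivial rotation permutes the rays and sectors
freely. Put a cell of weight zero in each new hole of period at least two.

\medskip\noindent{\bf Zones.}
Outside the pieces and the holes of period at least two there remain
invariant annuli and discs. On these we take $f$ to be a twist map
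$(r,\theta)\mapsto(r,\theta+\varrho(r))$, where $\varrho(r)$ is the rotation
number of the circle of radius $r$. The function $\varrho$ is prescribed at
the boundary, on the walls, and on a fixed cell at the center. Choose it
monotone between consecutive places where it is prescribed, and constant on
the new invariant holes. Wherever it takes the value $0$ or $1$, let it do
so on a whole interval.

\begin{definition}[{\bf Blocks and Necks}]\label{def:blocks}\rm
There are four kinds of {\bf blocks}.

\smallskip\noindent{\bf (i)}
The pseudo-Anosov pieces.

\smallskip\noindent{\bf (ii)}
The {\bf rotation blocks}: periodic pieces with rotation number not in
$\{0,1\}$.

\smallskip\noindent{\bf (iii)}
The {\bf plateaus} of {\bf level} $k\in\{0,1\}$: components of the union of
the periodic pieces with rotation number $k$ and the set $\{\varrho=k\}$.

\smallskip\noindent{\bf (iv)}
The {\bf end discs}: central discs of zones on which $\varrho$ is a
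constant not in $\{0,1\}$. An end disc is {\bf heavy} if it contains the
fixed cell of the zone, and {\bf empty} if it lies in a new invariant hole.

\smallskip\noindent
The remaining parts of the zones are annuli, called {\bf necks}. A neck is
{\bf low}, {\bf middle}, or {\bf high} according as $\varrho<0$,
$0<\varrho<1$, or $\varrho>1$ on it. A circle along which a plateau meets a
pseudo-Anosov block is a {\bf seam}. A plateau without seams whose outer
neck is middle is called a {\bf peak} if it has level zero and all its
inner necks are low. It is called a {\bf pit} if it has level one and all
its inner necks are high.
\end{definition}

\begin{remark}\label{rmk:monotone}\rm
The monotonicity of $\varrho$ has three consequences.

\smallskip\noindent{\bf (i)}
A neck which joins two plateaus of the same level contains a wall.
In particular, it is not a middle neck.

\smallskip\noindent{\bf (ii)}
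An annular plateau between two middle necks contains a cell of positive
weight. Otherwise it would lie in a zone, and $\varrho$ would not be monotone.

\smallskip\noindent{\bf (iii)}
A plateau which is a disc either contains a cell of positive weight or
fills the hole at a singular point.
\end{remark}

Finally we make room for new weights and jumps, using moves~(a) and~(b).
Put a cell of weight zero in each plateau, and a wall with jump zero in each
low and each high neck. In each neck, and for each $k\in\{0,1\}$ in the
closure of its interval $(-\infty,0)$, $(0,1)$ or $(1,\infty)$, deform
$\varrho$ so that it touches $k$ along a subannulus without crossing it.
Put a cell of weight zero in this subannulus. These {\bf touching annuli}
count as parts of the necks, not as plateaus. This completes the
{\bf normal form} of $f$. For $\om_0$ we take a form which is rotation
invariant in the zones and is the flat area form on the pseudo-Anosov
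blocks.

For a fixed point $x$ outside a hole $\Delta$ and its iterates, write
$\ell(x,\Delta)$ for the average of $\ell(x,\cdot)$ with respect to any
invariant probability measure carried by these iterates.

\begin{lemma}[{\bf Index Formula}]\label{le:index}
Consider a pseudo-Anosov block whose outer boundary has $p_0$ prongs and
rotation number $j_0/p_0$, and whose holes $\Delta_1,\dots,\Delta_n$ have
$p_1,\dots,p_n$ prongs. Then $\sum_{i\ge1}(2-p_i)=2+p_0$, and every interior
fixed point $x$ satisfies~\eqref{eq:index}. If $\Delta_i$ is invariant,
with boundary rotation number $j_i/p_i$, and $x_i\in\Delta_i$ is fixed, then
\begin{equation}\label{eq:hole}
j_i=\sum_{l\ne i}(2-p_l)\,\ell(x_i,\Delta_l)-j_0 .
\end{equation}
\end{lemma}

\begin{proof}
The first assertion is the Euler--Poincar\'e formula. The isotopy $f_t$
embeds the mapping torus of the block in $\R/\Z\times D$, and the stable
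foliation gives a line field tangent to its fibers. Let $\kappa(\gamma)$ be
the number of half turns of this line field along a loop $\gamma$. On the
meridian of $\Delta_i$ we have $\kappa=2-p_i$. A cohomology class of the
mapping torus is determined by its values on the meridians, up to a
multiple of the class $dt$. Hence there is a constant $e$ such that, per
unit time,
$$
\kappa(\gamma)=\sum_i(2-p_i)\,\ell(\gamma,\Delta_i)+e .
$$
Let $\gamma$ follow a prong near the outer boundary. The line field is
radial along $\gamma$, so $\kappa=2j_0/p_0$, and every linking number
equals $j_0/p_0$. Thus $e=-j_0$. An interior fixed point $x$ is hyperbolic,
so $\kappa=2\,\rot(x)=\mu(x)$ along its orbit. This gives~\eqref{eq:index}.
If $\gamma$ follows a prong near $\Delta_i$, then $\kappa=2j_i/p_i$ and
$\ell(\gamma,\Delta_i)=j_i/p_i$. This gives~\eqref{eq:hole}.
\end{proof}

\begin{definition}\label{def:upper}\rm
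The {\bf upper components} of the fixed point set are the peaks, the pits,
the centers of the empty end discs with $0<\varrho<1$, and the interior
fixed points of pseudo-Anosov blocks with $\mu=1$. The {\bf lower
components} are the plateaus of level zero other than peaks, and the
interior fixed points of pseudo-Anosov blocks with $\mu=0$.
\end{definition}

\begin{lemma}[{\bf Perturbation}]\label{le:perturb}
Let $f$ be in normal form and let $\nu,h$ be arbitrary as in
Definition~\ref{def:weighted}. Every realization has arbitrarily small
nondegenerate perturbations with the following property. Each generator of
index one lies near an upper component, and each generator of index zero
that occurs in a boundary lies near a lower component.
\end{lemma}

\begin{proof}
Near a plateau $F$ of level $k$ the realization is, up to $k$ full turns,
the time-one map of an autonomous Hamiltonian $K$ that vanishes on $F$.
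This function is radial in the adjacent necks and is a multiple
of~\eqref{eq:collar} beyond a seam. Call a boundary circle of $F$ which
borders on a neck {\it up} or {\it down}, according as $K$ increases or
decreases away from $F$. An outer circle is up when $\varrho<k$, and an
inner circle is up when $\varrho>k$. Declare the seams to be up if $k=0$
and down if $k=1$. Then the peaks are the plateaus of level zero with no up
circle, and the pits are those of level one with no down circle.

Choose a Morse function $G$ on $F$ which is radial near $\p F$, with normal
derivatives of these signs. If $k=0$, arrange that $G$ has one local maximum
when $F$ is a peak and none otherwise. If $k=1$, arrange that it has no
local minimum unless $F$ is a pit. Extend $G$ radially and monotonically,
affine in $\sigma$ near the seams, until it becomes locally constant.
Replace $K$ by $K+\eta G$ with $\eta>0$ small.

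By~(F3) the new fixed points near $F$ are the critical points of
$K+\eta G$, and their index is the Morse index plus $2k-1$. There are none
in the necks. Beyond a seam they lie where $\sin2\pi p\theta=\pm1$ and
$\sigma$ is small. They are saddles, because the second derivatives
of~\eqref{eq:collar} in $\sigma$ and in $\theta$ have opposite signs there.
So index one occurs only at peaks and pits, and index zero only at plateaus
of level zero. A touching annulus is treated in the same way with a radial
function $G$ without critical points, and it contributes no fixed point.

The interior fixed points of pseudo-Anosov blocks are nondegenerate, and so
are the centers of the empty end discs with $0<\varrho<1$. All other fixed
points are not relevant, and we perturb them generically. It remains to see
that a generator of index zero near a peak never occurs in a boundary. This
is Lemma~\ref{le:peak}.
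\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Curvature Flow}\label{sec:FLOW}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Assume that $W$ is in normal form. We keep $f$ fixed and change the weights
and the function $h$ linearly in time, at integer rates which are denoted by
a dot. The aim is that
\begin{equation}\label{eq:goal}
\dot\cA=-1\ \mbox{ on upper components},\qquad
\dot\cA=0\ \mbox{ on lower components}.
\end{equation}
The proof has six steps.

\step{1}{The relations between the boundary data of blocks and necks.}
Let $C$ be $\p D$ or an invariant boundary circle of a block. Let $s(C)$ be
the mass inside $C$ and define
$$
A(C):=h(C)+\int_{\text{outside }C}\ell(x,\cdot)\,\nu,\qquad
B(C):=A(C)+s(C).
$$
Here $x$ is a fixed point inside $C$, and the integral does not depend on
its choice. By~\eqref{eq:Waction} the following relations hold.

Consider a pseudo-Anosov or rotation block with outer boundary $C_0$ and
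holes $\Delta_i$ of mass $s_i$. Then $s(C_0)=\sum_is_i$. For a fixed point
$x$ of the block, and for an invariant hole with boundary $C_i$, we have
\begin{equation}\label{eq:block}
\begin{split}
\cA(x)&=A(C_0)+\sum_i\ell(x,\Delta_i)s_i,\\
A(C_i)&=A(C_0)+\sum_{l\ne i}\ell(x_i,\Delta_l)s_l .
\end{split}
\end{equation}
On a plateau of level zero, $A$ takes the same value on all boundary
circles, and this value is the action of the plateau. On a plateau of level
one the same is true of $B$. The total weight on a plateau is the value of
$s$ on its outer circle minus the sum of the values on its inner circles.
The center of an empty end disc has the action $A$.

Consider a neck. Let $m_0,m_1$ be the weights in its touching annuli at the
values $0,1$, and let $d$ be the sum of its jumps. Write $[X]$ for the value
of $X$ at the outer end minus its value at the inner end. Then
\begin{equation}\label{eq:neck}
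[s]=m_0+m_1,\qquad [A]=d-m_1,\qquad [B]=d+m_0 .
\end{equation}
Here $m_1=0$ in a low neck, $d=0$ in a middle neck, and $m_0=0$ in a high
neck.

These relations determine all values of $s$ and $A$ from the weights, the
jumps, and $h(\p D)=A(\p D)$. So it suffices to prescribe rates for all
these quantities which satisfy the same relations.

\step{2}{The rates on pseudo-Anosov blocks.}
In the notation of Lemma~\ref{le:index} put $\dot s_i:=p_i-2$ for every hole
and $\dot A(C_0):=j_0$. By that lemma and~\eqref{eq:block}, every interior
fixed point has $\dot\cA(x)=-\mu(x)$, as required in~\eqref{eq:goal}.
A boundary circle with $p$ prongs and rotation number $j/p$ has
\begin{equation}\label{eq:pA}
(\dot s,\dot A,\dot B)=
\begin{cases}
(p-2,\;-j,\;p-j-2),&\mbox{on an inner circle},\\
(-p-2,\;j,\;j-p-2),&\mbox{on the outer circle}.
\end{cases}
\end{equation}
For a hole of period at least two, $p_i-2$ is the rate of the weight of its
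cell. This rate is at least $-1$, and it is positive for the new cells.

\step{3}{The rates on rotation blocks and end discs.}
Suppose a rotation block has rotation number $j/m$ with $m\ge2$. It has one
invariant hole, with boundary $C_1$, and at least one orbit of $m$ cells of
positive weight. Give these $m$ weights the rate $-1$ and the other weights
in its periodic holes the rate zero. Put $\dot s(C_1):=0$, and put
$\dot A(C_1):=0,-1,-2$ according as $j<0$, $0<j<m$, or $j>m$.
By~\eqref{eq:block} we must then take
$$
\dot s(C_0)=-m,\qquad \dot A(C_0)=\dot A(C_1)+j,\qquad
\dot B(C_0)=\dot B(C_1)+j-m .
$$

Suppose a rotation block has integer rotation number $k\notin\{0,1\}$ and
$n\ge2$ holes. Put $\dot s(C_i):=-1$ for every hole, so that
$\dot s(C_0)=-n$. Put $\dot A(C_0):=-1$ if $k<0$, and $\dot B(C_0):=-1$ if
$k>1$. By~\eqref{eq:block},
$$
\dot A(C_i)=\dot A(C_0)-k(n-1),\qquad
\dot B(C_i)=\dot B(C_0)-(k-1)(n-1).
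$$

On the boundary of a heavy end disc put $\dot s:=-1$, and put $\dot A:=-1$
or $\dot B:=-1$ according as its neck is low or high. On the boundary of an
empty end disc put $\dot s:=0$ and $\dot A=\dot B:=-1$. This
gives~\eqref{eq:goal} at its center.

\step{4}{The rates on plateaus.}
Put $\dot A:=-1$ on the boundary of a peak and $\dot A:=0$ on that of every
other plateau of level zero. Put $\dot B:=-1$ on the boundary of a pit and
$\dot B:=-2$ on that of every other plateau of level one. Then
\eqref{eq:goal} holds on all plateaus. On a seam we have $j=0$ or $j=p$, so
these values agree with~\eqref{eq:pA}, which also prescribes $\dot s$ there.
On a circle bordering on a low or high neck put $\dot s:=-1$. On a circle
bordering on a middle neck put $\dot s:=-1$ if the inner end of this neck
lies on a peak or a pit, and $\dot s:=-2$ otherwise.

We check that the total weight on a plateau with $n$ inner circles has rate
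at least $-1$, and that a negative rate can be charged to a cell of positive
weight. Every inner circle has $\dot s\le-1$ and the outer circle has
$\dot s\ge-2$.

Suppose the outer circle has $\dot s\ge-1$. Then the rate is at least
$n-1$. If it is negative, the plateau is a disc and does not fill the hole
at a singular point, where $p-2>0$. So it contains a cell of positive
weight, by Remark~\ref{rmk:monotone}~(iii).

Suppose the outer circle has $\dot s=-2$. Then the outer neck is middle and
the plateau is neither a peak nor a pit. So some inner circle is a seam or
borders on a middle neck. The rate is at least $n-2\ge-1$. An inner seam has
$\dot s\le-3$, so the rate is negative only for an annulus between two
middle necks. This contains a cell of positive weight, by
Remark~\ref{rmk:monotone}~(ii).

\step{5}{The rates on necks.}
On $\p D$ take the same rates as at the inner end of the outermost neck.
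By~\eqref{eq:neck}, the rates at the two ends of a neck are realized by
increasing the weights in its touching annuli and the size of the jump at
its new wall, provided that
\begin{equation}\label{eq:cone}
\begin{array}{ll}
[\dot s]\ge0,\quad [\dot A]\ge0&\mbox{for a low neck},\\{}
[\dot A]\le0,\quad [\dot B]\ge0&\mbox{for a middle neck},\\{}
[\dot s]\ge0,\quad [\dot B]\le0&\mbox{for a high neck}.
\end{array}
\end{equation}
Steps~2--4 give the following table. Its first column applies to
pseudo-Anosov and rotation blocks, and its last column applies to these and
to heavy end discs.
$$
\begin{array}{l|l|l|l}
&\mbox{outer end}&\mbox{an end on a plateau}&\mbox{inner end}\\ \hline
\mbox{low}
&\dot A\ge0,\ \dot s\ge-1
&\dot A\in\{-1,0\},\ \dot s=-1
&\dot A\le-1,\ \dot s\le-1\\
\mbox{middle}
&\dot A\le-1,\ \dot B\ge-1
&\dot A\in\{-1,0\},\ \dot B\in\{-2,-1\}
&\dot A\ge0,\ \dot B\le-2\\
\mbox{high}
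&\dot B\le-2,\ \dot s\ge-1
&\dot B\in\{-2,-1\},\ \dot s=-1
&\dot B\ge-1,\ \dot s\le-1
\end{array}
$$
This proves~\eqref{eq:cone} unless the inner end lies on an empty end disc
or both ends lie on plateaus.

If the inner end lies on an empty end disc, the outer end bounds a new hole.
It therefore satisfies the first column and also $\dot s\ge0$. The inner end
has $\dot s=0$ and $\dot A=\dot B=-1$, so~\eqref{eq:cone} holds.

Suppose both ends lie on plateaus. If the neck is middle, the plateaus have
different levels, by Remark~\ref{rmk:monotone}~(i), and the outer one is
neither a peak nor a pit. By Step~4 the two ends then have the same rates.
If the neck is low then $[\dot s]=0$ and $[\dot A]\ge-1$. If it is high then
$[\dot s]=0$ and $[\dot B]\le1$. In these two cases the neck contains a wall
with nonzero integer jump, by Remark~\ref{rmk:monotone}~(i). If
\eqref{eq:cone} fails, we reduce the size of this jump at unit rate.

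\step{6}{Conclusion.}
Let $W_t$, $0\le t\le1$, be obtained by changing the weights and $h$ at
these rates. All weights remain nonnegative and no jump changes sign. So
$W_t$ is a weighted map, and $W':=W_1$ is integral. The inner end of the
outermost neck does not lie on an empty end disc, so it has $\dot s\le-1$.
Hence $W'$ has smaller mass than $W$.

By~\eqref{eq:goal}, the upper components of $W_t$ have actions in $\Z-t$ and
the lower components have actions in $\Z$. Fix a small $\eps$ and consider
the realizations of $W_t$. By Lemma~\ref{le:perturb} the pair $(a,b-t)$ is
$\frac14$-clear for each of them. So the first equation in~\eqref{eq:flow}
follows from Lemma~\ref{le:stable}. Again by Lemma~\ref{le:perturb}, the
value of a selector is $O(\eps)$-close to $\Z-t$. It is continuous in $t$,
and the second equation follows.
\end{proof}

\begin{corollary}\label{cor:weighted}
If $W$ is an integral weighted map, then $T_W(a,b)=0$ for all
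$a,b\in\Z+\frac12$, and $c(W)$ is the same for all selectors.
\end{corollary}

\begin{proof}
After finitely many applications of Theorem~\ref{thm:flow}, say $n$, the
mass is zero. By Lemma~\ref{le:reduce} we may then assume that there are no
cells or walls, that $f$ is a rotation, and that $h$ is a constant $h_n$.
There is a single fixed point, with action $h_n$. Hence $T_W(a,b)=0$ and
$c(W)=h_n+n$.
\end{proof}

\begin{example}\label{ex:braid}\rm
Let $0<\rho<1$ and $h=0$, and let three cells of weight $w$ be permuted by
the braid $\sigma_1\sigma_2^{-1}$. There is one pseudo-Anosov block, with one
prong at each boundary circle and $j_0=0$. It is surrounded by a plateau of
level zero. Each step removes one unit from each of the three cells, adds
one unit to the plateau, and leaves $h$ unchanged. After $w$ steps only a
peak of action zero remains. Hence $c(W)=w$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
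\section{The Smooth Case}\label{sec:SMOOTH}

\begin{lemma}[{\bf Closing}]\label{le:closing}
Let $H\in\cH_\rho$ be nondegenerate with time-one map~$\phi$, let $D$ be a
large disc, and let $\delta>0$. There is a weighted map $W=(f,\nu,h)$ without
walls, with rational weights and rational $h$, such that the following holds.

\smallskip\noindent{\bf (i)}
There is a path of area preserving maps from $\phi$ to $f$. They all have
the same fixed points with the same actions, and they agree near these
points.

\smallskip\noindent{\bf (ii)}
$|\cA_W(x)-\cA(x)|<\delta$ for every fixed point $x$.
\end{lemma}

\begin{proof}
There are finitely many fixed points. For each of them, $x$, let
$\ell^*_x$ be the Birkhoff average of the bounded function $\ell(x,\cdot)$.
It exists almost everywhere and has the same integral. Almost every point is
recurrent and not fixed. So, by~\eqref{eq:action}, there are such points
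$y_1,\dots,y_r$ on distinct orbits in the interior of $D$, and rational
numbers $w_i>0$ and $h$, with
$$
\Bigl|\,h+\sum_iw_i\,\ell^*_x(y_i)-\cA(x)\Bigr|<\delta/2
\qquad\mbox{for all }x .
$$
Choose disjoint round discs $U_i$ about $y_i$ in the interior of $D$ with
$\phi(U_i)\cap U_i=\emptyset$. If $y_i$ is periodic let $n_i$ be its period.
Otherwise choose a large $n_i$ with $\phi^{n_i}(y_i)\in U_i$. There is a
Hamiltonian isotopy $\psi_\lambda$, $0\le\lambda\le1$, supported in
$\bigcup_iU_i$, such that $\psi_1$ sends $\phi^{n_i}(y_i)$ to $y_i$ and fixes
$\phi^k(y_i)$ for $0<k<n_i$. We may prescribe the germs of $\psi_1$ at these
points. Choose them so that $f:=\psi_1\circ\phi$ has $f^{n_i}={\rm id}$
near~$y_i$.

Since $\phi$ displaces each $U_i$, the path $\psi_\lambda\circ\phi$
satisfies~(i). Take small discs about the points of the $f$-orbit of $y_i$
as cells, each of weight $w_i/n_i$. The discs $U_i$ contain no fixed point,
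so closing the orbit changes its total winding about $x$ by less than one.
Hence its average winding is as close to $\ell^*_x(y_i)$ as we like, and
(ii) follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:torsion} and~\ref{thm:unique}]
It suffices to consider nondegenerate $H$. Let $a<b$ not be action values,
and choose $\delta>0$ so that all actions have distance more than $5\delta$
from $a$ and $b$. Let $W$ be as in Lemma~\ref{le:closing}.

First follow the path from $\phi$ to $f$. Then move the area form linearly
from the standard form $\om$ to $\nu+\eps\om$, and move the constant
in~\eqref{eq:action} linearly to $h$. The fixed points do not change. Their
actions are constant on the first path. On the second they are affine
functions which, for small $\eps$, vary by less than $\delta$. Hence
$T_H(a,b)$ is the corresponding group of the realization of $W$, and $a,b$
may be moved by up to $\delta$. Along the second path the graph of a
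selector lies in finitely many lines of slope less than $\delta$ in absolute
value. So the selector changes by less than~$\delta$.

Now multiply all areas and actions by a large integer which makes $W$
integral, and move $a,b$ into $\Z+\frac12$. The rescaling carries selectors
to selectors. By Corollary~\ref{cor:weighted} we have $T_H(a,b)=0$, and any
two selectors differ at $H$ by at most $2\delta$. Since $\delta$ can be
taken arbitrarily small, Theorem~\ref{thm:unique} follows.

We have shown, for every $\rho$ and every window, that the matrix of $\p$
from index one to index zero has torsion free cokernel. This property is
preserved by transposition. So, by~(F2), it holds for every pair of
consecutive indices, and all the groups $\HF^{(a,b]}_k(H;\Z)$ are torsion
free. It also follows that the ranks of these matrices are the same over all
fields. These ranks count the finite bars contained in a given window, so
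they determine the finite bars. The remaining generator determines the
infinite bar. This establishes Theorem~\ref{thm:torsion}.
\end{proof}

\begin{corollary}\label{cor:pss}
Let $0<\rho<1$ and let $H\in\cH_\rho$ be nondegenerate. Then the spectral
invariant of $H$ is attained by a cycle which is the image of the generator
of the rotation under a chain level continuation map.
\end{corollary}

\begin{proof}
Let $c_{\rm im}(H)$ be the least action level of such a cycle, over all
regular continuation data. It is the action of a fixed point of index one.
By the gluing theorem, a composite of two continuation maps is again a
continuation map on the chain level. Hence
$|c_{\rm im}(H)-c_{\rm im}(H')|\le\sup|H-H'|$. So $c_{\rm im}$ extends to a
selector, and Theorem~\ref{thm:unique} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{The Saddles of a Peak}\label{app:peak}

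Let $u$ be a Floer cylinder from $x$ to $y$. Let $z$ be any other periodic
point, and let $\ell(x,z)$ and $\ell(y,z)$ now denote averages over its
orbit. Then
\begin{equation}\label{eq:positivity}
\ell(x,z)\ge\ell(y,z),\qquad \ell(x,y)\le\rot(x).
\end{equation}
The first inequality is positivity of intersections of $u$ with the trivial
cylinder over $z$. The second combines positivity of intersections with the
trivial cylinder over $x$ and the asymptotic winding bound of Hofer, Wysocki
and Zehnder~\cite{HWZ}. See~\cite{CG} for both in the Hamiltonian setting.

\begin{lemma}\label{le:peak}
Consider the perturbation constructed in the proof of
Lemma~\ref{le:perturb}. A generator $y$ of index zero near a peak $F$ has
coefficient zero in $\p x$ for every generator $x$ of index one.
\end{lemma}

\begin{proof}
In each neck adjacent to $F$ choose a circle close to $F$ with rational
rotation number. We may assume that the perturbation leaves these circles
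untouched. There are three cases.

\smallskip\noindent{\bf Case~1.} {\it $x$ lies in a hole of $F$.}
Let $z$ be a periodic point on the chosen circle in this hole. The neck is
low, so $\ell(x,z)<0$. Since $F$ has level zero, $\ell(y,z)=0$.
By~\eqref{eq:positivity} there is no Floer cylinder from $x$ to $y$.

\smallskip\noindent{\bf Case~2.} {\it $x$ lies outside the outer boundary of $F$.}
Let $z$ be a periodic point on the chosen circle in the outer neck. The
neck is middle, so $\ell(y,z)>0$. The points $y$ and $z$ lie in an invariant
disc which does not contain $x$, so $\ell(x,z)=\ell(x,y)$. If there were a
Floer cylinder from $x$ to $y$, then~\eqref{eq:positivity} would give
$0<\ell(x,y)\le\rot(x)<1$. This is impossible, because $\ell(x,y)$ is an
integer.

\smallskip\noindent{\bf Case~3.} {\it $x$ is the local maximum on $F$.}
Every Floer cylinder from $x$ to $y$ has energy $O(\eta)$, and so belongs to
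the local Floer complex of $F$. All boundary circles of $F$ are down. Hence,
by~(F3), the local Floer homology in degree one is $H_2(F,\p F;\Z)=\Z$.
Since $x$ is the only local generator of index one, it is a cycle of the
local complex. So the coefficient of $y$ in $\p x$ vanishes.
\end{proof}

\end{document}
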